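\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{{\sf E}}
\newcommand{\Prob}{{\sf P}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Var}{\mathrm{Var}}

\title{The widest threshold of a graph property at a given location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a threshold window of relative width $1/k$, for any increasing property of graphs on $n$ vertices, lies within a factor $k^{O(1)}$ of $n^{-v/m}$, where $v$ and $m\leq 16k$ are the numbers of vertices and edges of a balanced graph. The polynomial factor is necessary. This is an optimal quantitative form of Friedgut's theorem that coarse thresholds occur only at rational powers of $n$. We deduce that the largest relative width at $p=n^{-\alpha}$ has order $\sqrt{\ln\ln n/\ln n}$ for every badly approximable $\alpha\in(0,1)$, and equals $(\ln n)^{-1/2+o(1)}$ for almost every $\alpha\in(0,1)$.
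\end{abstract}

\section{Introduction}
\label{sc:intro}

Let $\mathcal{P}$ be a nontrivial increasing property of graphs on $[n]:=\{1,\ldots,n\}$ that is closed under isomorphism. Let $\mu_p(\mathcal{P})$ be the probability that $G(n,p)$ has $\mathcal{P}$, and define $p_a$ by $\mu_{p_a}(\mathcal{P})=a$. We call $[p_{1/4},p_{3/4}]$ the {\it window} of $\mathcal{P}$, and $\ln(p_{3/4}/p_{1/4})$ its {\it relative width}. For $p\leq 1/2$, let $\Delta(n,p)$ be the largest relative width of a window that contains $p$ (zero if there is no such window). How does $\Delta(n,p)$ depend on $p$?

By the theorem of Bollob\'as and Thomason~\cite{BT}, $\Delta(n,p)=O(1)$. This order is attained at the threshold $n^{-v/m}$ of a fixed {\it balanced} graph with $v$ vertices and $m$ edges, that is, a graph none of whose subgraphs has a larger ratio of edges to vertices. Friedgut~\cite{Friedgut} proved that it is attained nowhere else. In particular, $\Delta(n,n^{-\alpha})\to 0$ for irrational $\alpha$. For constant $p$, Friedgut and Kalai~\cite{FK} conjectured the bound $O(\ln^{-2}n)$, which was recently proved in~\cite{OpenAI} after progress in~\cite{BK,KKLMS}.

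Much less is known between these two cases. The general bound $\Delta(n,p)=O(\ln(1/p)/\ln n)$ of~\cite{FK,Talagrand} is trivial at $p=n^{-\alpha}$. The inequality of~\cite{OpenAI} gives $O(1/(p\ln^2n))$, which is trivial for $p\leq\ln^{-2}n$. To our knowledge, no rate has been given in Friedgut's theorem, and Perkins~\cite{Perkins} points out the lack of a general principle for the size of a window beyond the distinction between sharp and coarse. We answer the following questions.
\begin{enumerate}
\item Where can a window of relative width $1/k$ be located, when $k$ may grow with $n$?
\item How fast does $\Delta(n,n^{-\alpha})$ tend to zero for irrational $\alpha$?
\end{enumerate}

We start with a lower bound. Containing a fixed graph with $m$ edges is a property of relative width at least $1/m$, but there is no reason for its window to contain the prescribed $p$. Benjamini and Zhukovskii~\cite{BZ} met a similar difficulty when they needed, for every $n$, a first order property of $G(n,1/2)$ with probability close to $1/2$. Their idea is to fix the size of a witness and to admit its isomorphism types one at a time. Each type changes the probability only a little, so the desired value cannot be skipped. In our setting this gives the following.

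\begin{claim}
\label{cl:chain}
Suppose that $n^vp^m\leq 1/4$, and that with probability at least $1/2$ the graph $G(n,p)$ has a subgraph with $v$ vertices and $m$ edges. Then $\Delta(n,p)\geq 1/m$.
\end{claim}

\begin{proof}
List the isomorphism types $F_1,F_2,\ldots$ of graphs with $v$ vertices and $m$ edges. Let $\mathcal{P}_i$ be the property of containing one of $F_1,\ldots,F_i$, and let $\mathcal{P}_0=\emptyset$. Then $\mu_p(\mathcal{P}_i)-\mu_p(\mathcal{P}_{i-1})\leq n^vp^m\leq 1/4$. Hence $p$ lies in the window of the first $\mathcal{P}_i$ with $\mu_p(\mathcal{P}_i)\geq 1/2$.

By the Margulis--Russo formula~\cite{Russo}, $q\frac{d}{dq}\mu_q(\mathcal{P}_i)$ is the expected number of edges of $G(n,q)$ whose deletion destroys $\mathcal{P}_i$. A graph in $\mathcal{P}_i$ has at most $m$ such edges. So $\frac{d\ln\mu_q(\mathcal{P}_i)}{d\ln q}\leq m$, and the relative width is at least $(\ln 3)/m$.
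\end{proof}

There are so many isomorphism types that Claim~\ref{cl:chain} can move a window from $n^{-v/m}$ by a power of $m$. Our main result says that no property can move it further than a power of $m$.

\begin{theorem}
\label{th:main}
Let $k\geq 2$ be an integer.
\begin{enumerate}
\item There is an absolute constant $C$ such that, if $p\leq 1/2$ and $\Delta(n,p)\geq 1/k$, then some balanced graph with $v$ vertices and $1\leq m\leq 16k$ edges satisfies
$$
k^{-C}\leq pn^{v/m}\leq k^{C}.
$$
\item Let $\gamma\in(0,1/2)$ and $k_0(\gamma)\leq k\leq n$, where $k_0(\gamma)$ is sufficiently large. If $v/m\in[\gamma,1-\gamma]$ is a fraction with $m\leq k$, then $\Delta(n,p)\geq 1/k$ for every $p$ such that
$$
k^{-\gamma/2}\leq pn^{v/m}\leq 1-3/k.
$$
\end{enumerate}
\end{theorem}

For $k=o(\sqrt{\ln n/\ln\ln n})$, the intervals in part 1 that correspond to different fractions are disjoint. Therefore part 2 shows that only the value of $C$ can be improved.

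Recall that $\alpha$ is {\it badly approximable} if $|\alpha-v/m|\geq cm^{-2}$ for some $c>0$ and all fractions $v/m$. Quadratic irrationals are examples. It has {\it irrationality exponent $2$} if, for every $\varepsilon>0$, the same holds with $c_\varepsilon m^{-2-\varepsilon}$. This is true for almost every $\alpha$ and for all algebraic irrationals~\cite{Roth}.

\begin{theorem}
\label{th:orders}
Let $n\to\infty$.
\begin{enumerate}
\item Uniformly over $\exp(-\ln^{2/3}n)\leq p\leq 1/2$, we have $\Delta(n,p)=\Theta\left((\ln p/\ln n)^2\right)$. The upper bound holds for all $p\leq 1/2$.
\item If $\alpha\in(0,1)$ is badly approximable, then
$$
\Delta(n,n^{-\alpha})=\Theta\left(\sqrt{\frac{\ln\ln n}{\ln n}}\right).
$$
If $\alpha\in(0,1)$ has irrationality exponent $2$, then $\Delta(n,n^{-\alpha})=(\ln n)^{-1/2+o(1)}$.
\item For every $\varepsilon>0$ there is $c>0$ such that, for all large $n$, the set of $\alpha\in(0,1)$ with $c\leq\Delta(n,n^{-\alpha})\sqrt{\ln n/\ln\ln n}\leq 1/c$ has measure at least $1-\varepsilon$.
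\item There is an absolute constant $A$ such that, for every fixed rational $a/b\in(0,1)$, we have $\Delta(n,e^tn^{-a/b})=\Theta(|t|/\ln n)$ uniformly over $A\ln\ln n\leq|t|\leq\sqrt{\ln n}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Many natural thresholds have the form $p=n^{-a/b}(\ln n)^{\beta}$ with $\beta\neq 0$. Friedgut's theorem shows that they are sharp. Theorem~\ref{th:main} shows that their relative width is at most $(\ln n)^{-c}$ for some $c=c(\beta)>0$. Indeed, either $v/m=a/b$ and $k^C\geq(\ln n)^{|\beta|}$, or $|v/m-a/b|\geq 1/(16bk)$ and $k\geq(\ln n)^{1-o(1)}$.
\end{remark}

The known structure theorems for small $p$ depend at least exponentially on the total influence, which corresponds to our $k$. This is the case for Bourgain's appendix to~\cite{Friedgut} and its sharpening in~\cite{KLLM}, for Hatami's theorem~\cite{Hatami}, and for the recent solution of Friedgut's DNF conjecture by Liu and Meng. For the last of these, Filmus and Minzer~\cite{FM} obtained the optimal bound, which is exponential. We get a polynomial dependence from a bound on individual Fourier coefficients that is uniform in $p$ (Theorem~\ref{th:fourier}). For $p=1/2$, a bound of this type is due to Kelman, Kindler, Lifshitz, Minzer and Safra~\cite{KKLMS}. Our induction on the degree follows~\cite{BK,KKLMS}, and the new step is to make it work without losing a power of $p$ at each level. The closest earlier work on the constructive side is that of Hershko and Zhukovskii~\cite{HZ}. They used random balanced graphs and rational approximations of $\alpha$ to distinguish two copies of $G(n,n^{-\alpha})$ in first order logic.

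The two parts of Theorem~\ref{th:main} are proved in Sections~\ref{proof:1} and~\ref{proof:2}. Theorem~\ref{th:orders} is derived in Section~\ref{proof:3}.

\section{Proof of Theorem~\ref{th:main} part 1}
\label{proof:1}

The Fourier coefficients of a graph property are indexed by graphs. Graphs that are too dense to appear in $G(n,p)$ carry little weight. Graphs that are too sparse have many copies, so by symmetry their coefficients are small. This division comes from~\cite{Friedgut}. Our main task is to show that, when the total influence is small, small coefficients carry little weight as well.

Fix any $p\in(0,1)$ and a finite set $E$. Give $\{0,1\}^E$ the product measure with bias $p$, and put $s=p(1-p)$ and $\|f\|^2=\E f^2$. The functions $\phi_S(x)=\prod_{i\in S}(x_i-p)$, $S\subset E$, are orthogonal, and $\|\phi_S\|^2=s^{|S|}$. We write $f=\sum_Sf_S\phi_S$. The {\it degree} of $f$ is the largest $|S|$ with $f_S\neq 0$, and the {\it weight} of a family $\mathcal{A}$ of sets is
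$$
\wt_f(\mathcal{A})=\sum_{S\in\mathcal{A}}s^{|S|}f_S^2.
$$
Let $D_if=f|_{x_i=1}-f|_{x_i=0}$ and $D_T=\prod_{i\in T}D_i$. Then
\begin{equation}
\label{eq:derivative}
f_S=\E D_Sf,\qquad \|D_Tf\|^2=\sum_{S\supset T}s^{|S|-|T|}f_S^2 .
\end{equation}

Let $f$ be {\it Boolean}, that is, $\{0,1\}$-valued. Then $|D_Tf|\leq 2^{|T|}$. The normalised total influence of $f$ is
$$
K(f):=s\sum_{i\in E}\Prob(D_if\neq 0)=\sum_S|S|s^{|S|}f_S^2.
$$
In particular, $\Var f\leq K(f)$, and the sets of size greater than $k$ have weight at most $K(f)/k$.

For $J\subset E$ and $z\in\{0,1\}^{E\setminus J}$, let $f^z$ be the function on $\{0,1\}^J$ obtained by fixing the other coordinates to $z$. For $T\subset J$, and for random $z$,
\begin{equation}
\label{eq:restriction}
(f^z)_T=\sum_{S:\,S\cap J=T}f_S\phi_{S\setminus T}(z),\qquad
\E_zK(f^z)=s\sum_{i\in J}\Prob(D_if\neq 0)\leq K(f).
\end{equation}

\begin{theorem}
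\label{th:fourier}
For every $p\in(0,1)$, every Boolean $f$ and every integer $k\geq 2$,
$$
\wt_f\left\{S:\ 1\leq|S|\leq k,\ |f_S|\leq k^{-300|S|}\right\}\leq K(f)/k.
$$
\end{theorem}

\subsection{Overlapping pairs and the fourth moment}

The second inequality below is a form of the global hypercontractive inequality of Keevash, Lifshitz, Long and Minzer~\cite{KLLM}. We include the proof since we also need the first inequality.

\begin{claim}
\label{cl:overlap}
Let $h$ be a real function of degree at most $r$, let $w(A)=\|D_Ah\|^2$, and let $M=\max_{A\subset E}w(A)$. Then
$$
\Sigma:=\sum_{A,B\subset E}s^{|A\cup B|}w(A)w(B)\leq 8^rM\|h\|^2
\qquad\text{and}\qquad \E h^4\leq 72^rM\|h\|^2.
$$
\end{claim}

\begin{proof}
By (\ref{eq:derivative}), for every $R$,
$$
\sum_{A\supset R}s^{|A|-|R|}w(A)=\sum_{S\supset R}2^{|S|-|R|}s^{|S|-|R|}h_S^2\leq 2^rw(R).
$$
We group the pairs $A,B$ by $R=A\cap B$ and apply this bound twice, and then once more with $R=\emptyset$:
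$$
\Sigma\leq 4^r\sum_Rs^{|R|}w(R)^2\leq 4^rM\sum_Rs^{|R|}w(R)\leq 8^rM\|h\|^2.
$$
Next, the identity $(x_i-p)^2=s+(1-2p)(x_i-p)$ gives
$$
(h^2)_U=\sum_{A\cup B=U}(1-2p)^{|A\cap B|}\sum_{Q:\,Q\cap U=\emptyset}s^{|Q|}h_{A\cup Q}h_{B\cup Q}.
$$
By Cauchy--Schwarz, the inner sum is at most $\sqrt{w(A)w(B)}$ in absolute value. We may assume that $|U|\leq 2r$, so the outer sum has at most $9^r$ terms. Another application of Cauchy--Schwarz yields $\E h^4=\sum_Us^{|U|}(h^2)_U^2\leq 9^r\Sigma$.
\end{proof}

\subsection{Small coefficients}

Call a triple $(r,\delta,\eta)$ {\it admissible} if every Boolean $f$, on any finite set of coordinates, satisfies
$$
\wt_f\left\{S:\ 1\leq|S|\leq r,\ |f_S|\leq\delta^{|S|}\right\}\leq\eta K(f).
$$
Since $|f_{\{i\}}|\leq\Prob(D_if\neq 0)$, the triple $(1,\theta,\theta)$ is admissible for every $\theta>0$.

\begin{claim}
\label{cl:step}
Let $r\geq 2$ be an integer, $r'=\lfloor 3r/4\rfloor$, and $\delta,\eta\in(0,1]$. If $(r',\delta,\eta)$ is admissible, then so is $(r,\,2^{-24}\eta^{8/r}\delta,\,23\eta)$.
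\end{claim}

\begin{proof}
Let $f$ be Boolean, and put $\tau=2^{-20}\eta^{8/r}\delta$. The sets of size at most $r'$ are covered by the assumption. So it suffices to prove that the family
$$
\mathcal{B}=\left\{S:\ 3r/4<|S|\leq r,\ |f_S|\leq(\tau/16)^{|S|}\right\}
$$
has weight $\omega\leq 22\eta K(f)$. We first find a restriction under which Claim~\ref{cl:overlap} applies to the coefficients, and then use the assumption for the restricted functions.\\

{\it Choice of the restriction.} Let $h=\sum_{S\in\mathcal{B}}f_S\phi_S$ and $w(A)=\|D_Ah\|^2$. By (\ref{eq:derivative}), $w(A)\leq\|D_Af\|^2\leq 4^{|A|}$, and $w(A)=0$ for $|A|>r$. Thus Claim~\ref{cl:overlap} gives $\Sigma\leq 32^r\omega$.

Call $S\in\mathcal{B}$ {\it bad} if $S=A\cup B$ for some $A,B$ with $w(A)w(B)>\tau^{2|S|}$. For such $S$,
$$
f_S^2\leq 16^{-2|S|}\tau^{2|S|}\leq 64^{-r}w(A)w(B).
$$
So the bad sets have weight at most $64^{-r}\Sigma\leq\omega/4$.

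Choose $J\subset E$ uniformly at random. Let $\mathcal{C}$ consist of those $S\in\mathcal{B}$ for which $T=S\cap J$ satisfies
\begin{itemize}
\item[(i)] $|S|/4\leq|T|\leq 3|S|/4$;
\item[(ii)] $w(A)\leq\tau^{2|T|}$ whenever $T\subset A\subset S$.
\end{itemize}
Every $S\in\mathcal{B}$ has $|S|\geq 2$, so (i) holds with probability at least $1/2$. This follows from Chebyshev's inequality for $|S|\geq 8$ and is checked directly for $|S|\leq 7$. If (ii) fails both for $T$ and for $S\setminus T$, then $S$ is bad. Condition (i) and the distribution of $J$ are invariant under complementation. Hence every $S\in\mathcal{B}$ that is not bad belongs to $\mathcal{C}$ with probability at least $1/4$. We can therefore fix $J$ such that $\omega':=\wt_f(\mathcal{C})\geq 3\omega/16$.\\

{\it The restricted functions.} Let $g=\sum_{S\in\mathcal{C}}f_S\phi_S$. For $T\subset J$, put $a_T(z)=(f^z)_T$ and $b_T(z)=(g^z)_T$. Since $\omega'=\E fg=\E g^2$,
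\begin{equation}
\label{eq:inner}
\omega'=\sum_Ts^{|T|}\E a_Tb_T=\sum_Ts^{|T|}\E b_T^2.
\end{equation}
By (i), we may restrict these sums to $3r/16<|T|\leq r'$.

The function $b_T$ has degree at most $r$. For $R\subset E\setminus J$, (\ref{eq:derivative}) and (\ref{eq:restriction}) give
$$
\|D_Rb_T\|^2=\sum_{S\in\mathcal{C}:\ S\cap J=T,\ S\supset R}s^{|S|-|T|-|R|}f_S^2\leq w(T\cup R).
$$
If this sum is nonempty, then $w(T\cup R)\leq\tau^{2|T|}$ by (ii). So, by Claim~\ref{cl:overlap},
\begin{equation}
\label{eq:fourth}
\E b_T^4\leq 72^r\tau^{2|T|}\E b_T^2.
\end{equation}

For all real $a,b$ and $\beta>0$,
$$
|ab|\leq\frac{b^2}{4}+a^2{\bf 1}[|a|\leq\beta]+\eta a^2+\frac{b^4}{\eta^3\beta^2}.
$$
Indeed, the first two terms suffice when $|a|\leq\beta$, and the third suffices when $|b|\leq\eta|a|$. In the remaining case $|b|>\eta|a|>\eta\beta$, so $|ab|\leq b^2/\eta\leq b^4/(\eta^3\beta^2)$.

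We apply this to $a_T,b_T$ with $\beta=\delta^{|T|}$ and substitute in (\ref{eq:inner}). The first term contributes $\omega'/4$. The second contributes at most $\eta\E_zK(f^z)\leq\eta K(f)$, because $f^z$ is Boolean and $(r',\delta,\eta)$ is admissible. The third contributes at most $\eta\E_z\Var f^z\leq\eta K(f)$. By (\ref{eq:fourth}), the fourth contributes at most
$$
\eta^{-3}72^r(\tau/\delta)^{3r/8}\omega'=(72\cdot 2^{-7.5})^r\omega'\leq\omega'/4.
$$
Hence $\omega'\leq 4\eta K(f)$, and $\omega\leq 16\omega'/3\leq 22\eta K(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fourier}]
Let $r_0=k$ and $r_{i+1}=\lfloor 3r_i/4\rfloor$, and stop at $r_j=1$. Then $(4/3)^j\leq k$, so $23^j\leq k^{11}$ and $2^{24j}\leq k^{58}$. Moreover, $\sum_{i<j}1/r_i\leq 2$.

Start from $(1,\theta,\theta)$ with $\theta=k^{-12}$, and apply Claim~\ref{cl:step} $j$ times. All values of $\eta$ lie in $[\theta,1/k]$. We arrive at an admissible triple $(k,\delta,\eta)$ with $\eta\leq 1/k$ and $\delta\geq 2^{-24j}\theta^{17}\geq k^{-262}$.
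\end{proof}

\subsection{Graph properties}
\label{sc:graphs}

Now let $E={[n]\choose 2}$. We view $S\subset E$ as a graph without isolated vertices, and denote its number of vertices by $v(S)$. A Boolean function is {\it invariant} if it is unchanged by permutations of $[n]$. It need not be monotone.

\begin{claim}
\label{cl:location}
Let $f$ be invariant and let $k\geq 2$ be an integer. Suppose that no balanced graph with $v$ vertices and $1\leq m\leq k$ edges satisfies $k^{-604}\leq sn^{v/m}\leq k^{604}$. Then $\Var f\leq(2K(f)+1)/k$.
\end{claim}

\begin{proof}
For $1\leq|S|\leq k$, let $\rho(S)$ be the minimum of $v(T)/|T|$ over nonempty $T\subset S$. It is attained by a balanced graph. So every such $S$ is either {\it dense}, meaning that $sn^{\rho(S)}<k^{-604}$, or {\it sparse}, meaning that $sn^{\rho(S)}>k^{604}$.

A dense $S$ contains a graph $T$ with $v$ vertices and $m\geq 1$ edges such that $n^vs^m<k^{-604m}$. The supersets of $T$ have weight $s^m\|D_Tf\|^2\leq(4s)^m$. Given $m$, there are at most $2m\leq 2^m$ values of $v$, and for each of them at most $n^v(2m^2)^m$ graphs $T$. Thus the dense sets have weight at most
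$$
\sum_{m=1}^k(16k^2\cdot k^{-604})^m\leq 1/k.
$$

Let $S$ be sparse, with $v$ vertices and $m$ edges. Then $n^vs^m>k^{604m}$. Since $v\leq 2m\leq k^2$, there are at least ${n\choose v}\geq(n/v)^v\geq n^vk^{-4m}$ copies of $S$ in $E$. They all have the same coefficient, and their total weight is at most $1$. Hence $f_S^2\leq k^{-600m}$. By Theorem~\ref{th:fourier}, the sparse sets have weight at most $K(f)/k$. The sets with more than $k$ edges add at most $K(f)/k$.
\end{proof}

To finish the proof, let $f$ be the indicator of a property whose window contains $p\leq 1/2$ and has relative width at least $1/k$. The window contains an interval with endpoint $p$ and length $1/(2k)\leq 1/4$ on the logarithmic scale. On this interval $\mu_q$ grows by at most $1/2$, so $q\frac{d\mu_q}{dq}\leq k$ at one of its points $q$. By the Margulis--Russo formula, $K(f)=q(1-q)\frac{d\mu_q}{dq}$ at bias $q$. Therefore, at bias $q$,
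\begin{equation}
\label{eq:point}
\Var f\geq 3/16,\qquad K(f)\leq k,\qquad p/4\leq s\leq 2p.
\end{equation}
Since $(2k+1)/(16k)<3/16$, the conclusion of Claim~\ref{cl:location} fails with $16k$ in place of $k$. So some balanced graph with $m\leq 16k$ edges satisfies $(16k)^{-604}\leq sn^{v/m}\leq(16k)^{604}$. As $k\geq 2$, this proves part 1.

\section{Proof of Theorem~\ref{th:main} part 2}
\label{proof:2}

To use Claim~\ref{cl:chain}, we must find a subgraph with $v$ vertices and $m$ edges in $G(n,p)$, although each particular type is unlikely to appear. For this we need a rich family of balanced graphs. We take a cycle with evenly distributed chords, in the spirit of~\cite{RV}, and choose the far ends of the chords at random (compare~\cite{HZ}).

\begin{claim}
\label{cl:balanced}
Let $v\leq n$ and $1\leq d:=m/v\leq v/20$. There is a random graph $H\subset{[n]\choose 2}$ that is always balanced, has $v$ vertices and $m$ edges, and satisfies
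$$
\Prob(T\subset H)\leq(v/n)^{v(T)}(9d/v)^{|T|}\qquad\text{for every }T\subset{[n]\choose 2}.
$$
\end{claim}

\begin{proof}
Start with the cycle on $\mathbb{Z}_v$, and let
$$
c_i=\lfloor(i+1)(d-1)\rfloor-\lfloor i(d-1)\rfloor\leq d.
$$
These numbers have period $v$, and their sum over a period is $m-v$. Independently for each $i$, join $i$ to a uniformly random $c_i$-subset of $\{i+2,\ldots,i+\lfloor(v-1)/2\rfloor\}$. The latter set has at least $v/3$ elements. We say that $i$ {\it owns} these chords. No edge is drawn twice, so there are $m$ edges in total.

A proper subset $U\subset\mathbb{Z}_v$ splits into maximal arcs. An arc of $u$ vertices contains $u-1$ edges of the cycle and owns fewer than $u(d-1)+1$ chords. So $U$ spans at most $d|U|$ edges, and the graph is balanced. Let $H$ be its image under an independent uniformly random injection $\mathbb{Z}_v\to[n]$.

The vertex set of $H$ contains that of $T$ with probability at most $(v/n)^{v(T)}$. Given the vertex set, the cycle is a uniformly random Hamilton cycle on it. It contains $j$ given edges with probability at most $2^j/((v-1)\cdots(v-j))$ if $j<v$, and at most $2/(v-1)!$ if $j=v$. Since $v\geq 20$, both bounds are at most $(6/v)^j$. Given the injection, $j$ given pairs are all chords with probability at most $(3d/v)^j$. Summing over the splittings of $T$ into cycle edges and chords, we get the factor $(6/v+3d/v)^{|T|}\leq(9d/v)^{|T|}$.
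\end{proof}

We use the following theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP} (see also~\cite{PP}). There is an absolute constant $C_1$ with this property: if a random $m$-element set $H$, $m\geq 2$, satisfies $\Prob(T\subset H)\leq q^{|T|}$ for all $T$, and $p\geq C_1q\ln m$, then the binomial random subset of density $p$ contains a possible value of $H$ with probability at least $1/2$.

Let $k$ and $v/m$ be as in part 2. Multiplying $v$ and $m$ by the same integer, we may assume that $k/2\leq m\leq k$. Then $\gamma k/2\leq v\leq n$ and $1\leq d\leq 1/\gamma$, so Claim~\ref{cl:balanced} applies for large $k$. Since $H$ is balanced, $T\subset H$ is possible only if $v(T)\geq|T|/d$. Hence we may take $q=(9d/v)(v/n)^{v/m}$. For large $k$,
$$
C_1q\ln m\leq\frac{9C_1\ln k}{\gamma}\left(\frac{\gamma k}{2}\right)^{-\gamma}n^{-v/m}\leq k^{-\gamma/2}n^{-v/m}\leq p.
$$
On the other hand, $n^vp^m\leq(1-3/k)^{k/2}<1/4$. Claim~\ref{cl:chain} gives $\Delta(n,p)\geq 1/m\geq 1/k$.

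\section{Proof of Theorem~\ref{th:orders}}
\label{proof:3}

Throughout this section, $n$ is large and $L=\ln n$.

\subsection{Large $p$}

Let $\ell=\ln(1/p)$ and $D=L/\ell$.

\subsubsection{The lower bound}

Here we cannot afford the factor $\ln m$ from Section~\ref{proof:2}, so we compute the second moment. Suppose that $\ell\leq L^{2/3}$, so that $\ell\leq D^2$ and $D\to\infty$. Let $v=\lceil 40D\rceil$, and let $m$ be the least integer with $n^vp^m\leq 1/4$. Then $vD\leq m\leq vD+3$, so $D\leq d=m/v\leq v/20$. Also $n^vp^m>p/4\geq p^3$, which gives
\begin{equation}
\label{eq:dense}
np^d\geq e^{-3\ell/v}\geq e^{-3D/40}\geq 2v^2(3/4)^d.
\end{equation}

Let $H,H'$ be independent copies of the graph from Claim~\ref{cl:balanced}, and let
$$
X=p^{-m}\sum_F\Prob(H=F)\,{\bf 1}[F\subset G(n,p)].
$$
Then $\E X=1$. Put $y=(9d/v)(1/p-1)$, and note that $1+y\leq(1+p)/(2p)\leq 3/(4p)$. We group the subgraphs $T$ of $H$ by their vertex sets and use that $H$ is balanced:
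$$
\E X^2=\E p^{-|H\cap H'|}=\E\sum_{T\subset H\cap H'}(1/p-1)^{|T|}
\leq\sum_{u=0}^v{v\choose u}\left(\frac{v}{n}\right)^u(1+y)^{du}.
$$
By (\ref{eq:dense}), this is at most $(1+1/(2v))^v<2$. Therefore $\Prob(X>0)\geq 1/2$, and Claim~\ref{cl:chain} gives $\Delta(n,p)\geq 1/m=\Omega(D^{-2})$.

\subsubsection{The upper bound}

For $p\leq 1/L$, the bound follows from Theorem~\ref{th:main} and $v/m\geq\sqrt{2/m}$. To cover all $p$, we repeat the vertex block argument of~\cite{OpenAI} with a larger degree cutoff. The method of this subsection is theirs. We show that every invariant $f$ satisfies
\begin{equation}
\label{eq:block}
\Var f=O\left((\ln s/L)^2\right)K(f).
\end{equation}
By (\ref{eq:point}), it then follows that $\Delta(n,p)\geq 1/k$ implies $k=\Omega(D^2)$. Together with $\Delta(n,p)=O(1)$, this proves part 1.

Let $r=\lfloor L/(20\ln(1/s))\rfloor$. If $r=0$, then (\ref{eq:block}) follows from $\Var f\leq K(f)$. So assume that $r\geq 1$, and note that $s^{-r}\leq n^{1/20}$. For $h$ of degree at most $r$, Claim~\ref{cl:overlap} with $M\leq s^{-r}\|h\|^2$ gives
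$$
\E h^4\leq s^{-5r}\|h\|^4\leq n^{1/4}\|h\|^4.
$$

Let $g$ be a Boolean function such that $I_i:=\Prob(D_ig\neq 0)\leq K(g)/(s\sqrt{n})$ for all $i$. Let $h_i$ be the part of $D_ig$ of degree at most $r$. By H\"older's inequality, $\|h_i\|^2=\E h_iD_ig\leq n^{1/16}\|h_i\|I_i^{3/4}$. Hence
$$
W:=\wt_g\{T:\,1\leq|T|\leq r\}\leq s\sum_i\|h_i\|^2\leq sn^{1/8}\sum_iI_i^{3/2}\leq n^{-1/10}K(g)^{3/2}.
$$
Since $W\leq 1$, we get $W\leq W^{2/3}\leq n^{-1/15}K(g)$.

Let $U$ be a uniformly random set of $u=\lceil\sqrt{n}\rceil$ vertices, and let $J$ be the set of pairs that meet $U$. Every $f^z$ is invariant under permutations of $U$, whose orbits on $J$ have size at least $u$. So the last bound applies to $g=f^z$. Averaging over $z$ and $U$ with the help of (\ref{eq:restriction}), we obtain
$$
\sum_S\Prob(1\leq|S\cap J|\leq r)\,s^{|S|}f_S^2\leq n^{-1/15}\,\frac{2u}{n}\,K(f).
$$
A graph $S$ with $1\leq|S|\leq r^2/2$ has at most $L^2$ vertices, and one of them has degree at most $r$. With probability at least $u/(2n)$, this is the only vertex of $S$ in $U$. So these graphs have weight at most $4n^{-1/15}K(f)$. The larger graphs have weight at most $2K(f)/r^2$, and (\ref{eq:block}) follows.

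\subsection{Irrational exponents}

Let $p=n^{-\alpha}$, so that $\ln(pn^{v/m})=-(\alpha-v/m)L$. By part 1 of Theorem~\ref{th:main}, if $2\leq k\leq L$ and $\Delta(n,p)\geq 1/k$, then
\begin{equation}
\label{eq:approx}
|\alpha-v/m|\leq C\ln L/L\qquad\text{for some fraction with }m\leq 16k.
\end{equation}
For badly approximable $\alpha$ this forces $k=\Omega(\sqrt{L/\ln L})$, and for irrationality exponent 2 it forces $k\geq L^{1/2-o(1)}$. These are the upper bounds in part 2.

For the lower bounds, let $\gamma=\min\{\alpha,1-\alpha\}/2$. The convergents $v_i/m_i$ of $\alpha$ lie on alternate sides of $\alpha$, and $|\alpha-v_i/m_i|<1/(m_im_{i+1})$. Hence $m_{i+1}=O(m_i)$ in the first case and $m_{i+1}=m_i^{1+o(1)}$ in the second. Let $v/m$ be the first convergent below $\alpha$ with $m^2\geq 8L/(\gamma\ln L)$. Then $m=O(\sqrt{L/\ln L})$ or $m=L^{1/2+o(1)}$, respectively. In both cases,
$$
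L^{-o(1)}\leq(\alpha-v/m)L\leq L/m^2\leq(\gamma/2)\ln m.
$$
So part 2 of Theorem~\ref{th:main} applies with $k=m$.\\

We now prove part 3. We may assume that $\varepsilon<1$. Let $\gamma=\varepsilon/20$, and consider only $\alpha\in[2\gamma,1-2\gamma]$. For $k=\lceil c_0\sqrt{L/\ln L}\rceil$, the set of $\alpha$ satisfying (\ref{eq:approx}) has measure $O(k^2\ln L/L)=O(c_0^2)$. This is at most $\gamma$ for small $c_0$, which gives the upper bound.

For the lower bound, let $\xi=\gamma\ln L/(10L)$ and $k=\lceil\sqrt{2/(\gamma\xi)}\rceil$. By Dirichlet's theorem, there is a fraction with $m\leq k$ and $|\alpha-\xi-v/m|\leq 1/(mk)$. The set of $\alpha$ for which this holds with some $m\leq\gamma k$ has measure at most $\sum_{m\leq\gamma k}2(m+1)/(mk)\leq 4\gamma$. For all other $\alpha$, the error is at most $1/(\gamma k^2)\leq\xi/2$, so
$$
\frac{\gamma}{20}\ln L\leq(\alpha-v/m)L\leq\frac{3\gamma}{20}\ln L\leq\frac{\gamma}{2}\ln k.
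$$
Thus $\Delta(n,p)\geq 1/k$ by part 2 of Theorem~\ref{th:main}. In total we have excluded a set of measure at most $9\gamma<\varepsilon$.

\subsection{Exponents close to a rational number}

Let $p=e^tn^{-a/b}$ with $a,b$ coprime, and take $A=2C$. We have
$$
\ln(pn^{v/m})=t-\frac{(am-bv)L}{bm}.
$$
If $2\leq k\leq L$ and $\Delta(n,p)\geq 1/k$, then this quantity is at most $C\ln L\leq|t|/2$ in absolute value for some $m\leq 16k$. So $am\neq bv$, and $L/(16bk)\leq 2|t|$. This proves the upper bound in part 4.

For the lower bound, let $\sigma$ be the sign of $t$. For all $m$ in a certain residue class modulo $b$, there is an integer $v$ with $am-bv=\sigma$, and then $\ln(pn^{v/m})=t-\sigma L/(bm)$. As a function of real $m>0$, this expression is monotone and equals $-2$ at $m^*=L/(b|t+2|)\geq\sqrt{L}/(2b)$. Choose $m$ in the residue class with $|m-m^*|\leq b$, on the side of $m^*$ where the expression is at most $-2$. Its value differs from $-2$ by at most $L/(mm^*)=O(1)$. Since $m\to\infty$ and $v/m\to a/b$, part 2 of Theorem~\ref{th:main} applies with $k=m=\Theta(L/|t|)$. This completes the proof of Theorem~\ref{th:orders}.

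\section{Other locations and models of random graphs}

Every location $p=n^{-\alpha}$ with $\alpha\in[2\gamma,1-2\gamma]$ admits a window of relative width $\Omega(\ln\ln n/\ln n)$. To see this, apply part 2 of Theorem~\ref{th:main} with $k=m=\lceil 4L/(\gamma\ln L)\rceil$ and the largest $v$ such that $(\alpha-v/m)L\geq 1$. By part 4 of Theorem~\ref{th:orders}, this order is attained at $n^{-1/2}(\ln n)^A$. So, among these locations, the sharpest thresholds are forced just outside a polylogarithmic neighbourhood of a fixed rational power of $n$.

We have not determined the order of $\Delta(n,p)$ at every $p$. Part 1 of Theorem~\ref{th:main} allows a wide window on either side of $n^{-v/m}$, while our construction only moves windows to the left. This matters when $\alpha$ has an unusually good rational approximation from above. We expect that, to the right of $n^{-v/m}$, the exponent $C$ can be taken to tend to zero as the reduced denominator of $v/m$ grows. We have also left open the exact order for $\ln^{2/3}n\ll\ln(1/p)\ll\ln n$ and for $p\leq n^{-1+o(1)}$, although our upper bounds apply there.

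Finally, Theorem~\ref{th:fourier} assumes neither symmetry nor monotonicity, and the counting in Section~\ref{sc:graphs} uses only that an edge has a bounded number of vertices. Hence part 1 of Theorem~\ref{th:main} holds for uniform hypergraphs as well, with $C$ depending on the uniformity. It would be interesting to find the corresponding locations for other symmetry groups, for example for affine invariant properties of random subsets of $\mathbb{F}_2^n$.

\end{document}
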